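# The configuration space integral for links is the Kontsevich integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the configuration space integral of a framed link is its Kontsevich integral, by counting solutions of linear systems and evaluating one Gaussian integral. The vanishing of the anomaly in degrees greater than one is obtained as a consequence instead of being assumed.

## 1. Introduction

Let $Z$ be the configuration space integral, $Z^{\rm Kon}$ the framed Kontsevich integral ($\hat Z_f$ in [LM]), and $\theta$ the diagram with one chord. We prove the following theorem.

**Theorem 1.1.** *Let $L$ be a smooth oriented link in $\mathbb R^3$, and let $L_0$ be this link with the zero framing. Let $I(K)$ be the Gauss integral of a component $K$. Then*
$$Z(L)=Z^{\rm Kon}(L_0)\prod_K\exp\Big(\frac{I(K)}2\,\theta_K\Big).$$
*In other words, $Z$ and $Z^{\rm Kon}$ agree when each component is framed by its Gauss integral.*

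Poirier [P1] derived this statement from the vanishing of the anomaly announced by Yang [Ya]. Later work treats that vanishing as an open problem, settled in even degrees and in low odd degrees [P2, L1, L2]. We use no result of [P1] or [Ya].

We keep Poirier's plan: shrink the link horizontally, find an associator, and apply the uniqueness theorem of Le and Murakami. Two changes shorten the proof.

First, following D. Thurston [Th], we count configurations whose edges have prescribed generic directions. On straight strands this is linear algebra. It replaces the limit configuration spaces, the flat connection and its extension to the boundary, and the invariance theorem for tangles with extrema.

Second, we compute the value of a crossing directly, in one page (Lemma 3.3). This replaces both [Ya] and the formula relating the crossing to the anomaly. The Gaussian identity behind the computation is essentially that of Balduf and Gaiotto [BG]; see also [WW, BH]. We prove it here. To our knowledge it has not been applied to this problem before. Lescop [L2] had treated the graphs with fewer than three legs on one strand.

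We write $\mathbb R^3=\mathbb C\times\mathbb R$ and call the last coordinate the *height*.

**Definition 1.2.** A *graph* $G$ has a finite set $V=U\sqcup T$ of vertices and a set $E$ of edges, without loops or multiple edges. The vertices in $U$, called *legs*, are univalent, and those in $T$ are trivalent. Every component has a leg. We fix orientations of the edges and cyclic orders at the trivalent vertices. The *degree* is $n=|V|/2$, so that
$$2|E|=3|T|+|U|,\qquad |E|=|T|+n.$$

For an oriented one-manifold $M$, let $\mathcal A(M)$ be the real vector space spanned by graphs with their legs attached to $M$, modulo AS, IHX and STU, and completed by degree [BN]. Reversing a component of $M$ multiplies a diagram by $-1$ for each leg on that component. The commutative algebra $\mathcal A(\mathbb R)\cong\mathcal A(S^1)$ acts on each component $K$ by insertion, and $a_K$ denotes the action of $a$. Limits are taken degree by degree.

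**Definition 1.3.** Let $L$ be an embedding of $M$ in $\mathbb R^3$. A *configuration* of $G$ on $L$ is a map $x:V\to\mathbb R^3$ which sends $U$ injectively into $L$ and has all its edge vectors $x_e$ nonzero. It determines a diagram $[G,x]\in\mathcal A(M)$ and a point $\Psi(x)=(x_e/|x_e|)_e$ of $(S^2)^E$.

The space $C_G(L)$ of configurations has one coordinate for each half-edge. It is oriented by listing these coordinates edge by edge, origin first [L2, §4]. With $\Omega$ the product of the standard area forms of total mass one, put
$$Z(L)=\sum_G\frac1{|\operatorname{Aut}G|}\int_{C_G(L)}[G,x]\,\Psi^*\Omega. \tag{1}$$

Grouping configurations by their diagrams turns (1) into the usual sum over diagrams. Its terms do not depend on the orientations chosen for $G$.

Besides the theorem of Le and Murakami, stated in Section 2, we use three standard facts.

- **Variation** ([AF], [P2, §1.3]). There are an isotopy invariant $Z^0$ and an element $\alpha\in\mathcal A(\mathbb R)$ without constant term, the *anomaly*, such that for every link
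$$Z(L)=Z^0(L)\prod_K\exp(I(K)\,\alpha_K). \tag{2}$$
We assume nothing about the value of $\alpha$.

- **Faces** ([BT, AF, P2, L3]). Formula (2) comes from Stokes' theorem on compactified configuration spaces, whose non-anomalous faces cancel. We recall this cancellation in §3.5.

- **Finiteness** ([Wi], [vdD, Ch. 3]). Call a set *definable* if it is first-order definable in the real field with the exponential function. In a definable family of sets, the number of isolated points is uniformly bounded.

## 2. Sketch of the proof

We state four propositions and deduce the theorem from them. Their proofs are in Section 3.

**Definition 2.1.** A *word* is a complete bracketing of a finite, possibly empty, row of letters. A *move* changes one subword in one of the following ways.

- A *reassociation* replaces $((w_1w_2)w_3)$ by $(w_1(w_2w_3))$, or conversely.
- A positive or negative *crossing* replaces $(w_1w_2)$ by $(w_2w_1)$.
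- A *cap* deletes a two-letter subword, and a *cup* creates one.

The $w_k$ are the *blocks* of the move. A *presentation* is a finite sequence of moves, read upwards. It describes a tangle diagram with the blackboard framing.

Every framed link has a presentation whose crossings exchange single letters. We use only such presentations for links.

Let $0<\varepsilon,\lambda<1/4$. The *standard position* of a word in $\mathbb R\subset\mathbb C$ is defined by induction. A single letter is at $0$. If $w'$ and $w''$ have standard positions $z'$ and $z''$, then $(w'w'')$ has standard position $(\varepsilon z',1+\varepsilon z'')$. So a subword at depth $r$ occupies its own standard position, transformed by a map $z\mapsto c+\varepsilon^rz$.

Fix a planar arc $\cap$, given by $s\mapsto(\sigma(s),-s^2)$ for $s\in\mathbb R$. Here $\sigma$ is smooth and nondecreasing, equals $0$ for $s\le-1$ and $1$ for $s\ge1$, and has $\sigma'(0)>0$. Let $\cup$ be this arc turned upside down.

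**Definition 2.2.** The *model* $L_{\varepsilon,\lambda}$ of a presentation is a stack of slices of height one. In each slice, every letter moves in $\mathbb C$ as an affine function of the height $t\in[0,1]$. Each move starts and ends in standard position. We put a motionless slice at the bottom and at the top of the stack, and allow others between moves.

- A reassociation takes one slice. We put $b(t)=(0,t,1)$, or $b(t)=(0,1-t,1)$ for the converse move.
- A crossing of sign $\pm$ takes two slices. Let $b_1$ go from $0$ to $(1\mp i)/2$ in the first and then to $1$ in the second, and let $b_2=1-b_1$. The block $w_k$ is translated so that its first letter is at $c+\varepsilon^rb_k(t)$.
- A cap takes two slices. In the first, nothing moves. In the second, the remaining letters go to their new standard position. A cup is the same construction upside down.

Multiply all horizontal coordinates by $\lambda$. In the motionless slice of each cap or cup, join the two strands concerned by a homothetic copy of $\cap$ or $\cup$, with its extremum at mid-height.

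Finally, round the corners. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ near $0$ and to $1$ outside $[-1,1]$. At height $k+s$, where $k\in\mathbb Z$ and $|s|\le1/2$, use the position that the letters had at height $k+s\chi(s/\varepsilon)$.

We build $\sigma$ and $\chi$ from $e^{-1/s}$, so the models form a definable family. Away from the curved parts of caps and cups, the strands have slope $O(\lambda)$ with respect to the vertical, uniformly in $\varepsilon$.

Call the slices of reassociations and crossings *active*. In the *straight part* $\varepsilon\le t\le1-\varepsilon$ of an active slice, a strand of the block $w_k$ has the equation
$$z=\lambda c+\delta\,\big(b_k(t)+\varepsilon g(t)\big),\qquad \delta=\lambda\varepsilon^r. \tag{3}$$
Here $g$ is an affine function which depends on the strand and stays bounded as $\varepsilon\to0$. Each block keeps its shape up to translation and positive dilation. Its strands therefore lie on lines which are parallel, or which meet at one point outside the slice.

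**Definition 2.3.** Let $b$ be the path of an active slice. For a connected graph $G$ with a chosen leg $u_0$, let $C_G(b)$ be the space of pairs $(t,y)$ such that:

- $0<t<1$;
- $y$ is a configuration on the upward lines $\{b_k(t)\}\times\mathbb R$, with a leg on each line;
- $y_{u_0}$ has height zero.

We orient it by letting $t$ take the place of the height of $u_0$. The choice of $u_0$ is immaterial.

For a general graph, take one such pair for each component, with distinct times, and stack the diagrams in the order of these times. Formula (1) then defines $Z(b)$.

The *duplication* of a diagram onto the blocks is the sum of all ways of lifting each leg from the line $k$ to a strand of $w_k$.

**Proposition 2.4.** *For every presentation $D$, the integral $Z(L_{\varepsilon,\lambda})$ has a limit $Z^l(D)$ as $(\varepsilon,\lambda)\to(0,0)$. This limit is a product over the slices. An active slice contributes the duplication of $Z(b)$, a slice containing a cap or cup contributes $Z(\cap)$ or $Z(\cup)$ on that arc, and the other slices contribute $1$.*

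**Proposition 2.5.** *Let $D$ and $D'$ be presentations without caps or cups, with the same bottom word and the same top word. If they describe isotopic braids, then $Z^l(D)=Z^l(D')$.*

Let $\Phi$ be $Z(b)$ for $b(t)=(0,t,1)$, and let $R$ be the value of a positive crossing of two letters. Write $\Delta_k$ for the doubling of strand $k$. Write $\epsilon_k$ for its deletion, which kills the diagrams with a leg on it. Superscripts relabel the strands.

**Proposition 2.6.** *The converse reassociation has the value $\Phi^{-1}$, and*
$$\begin{gathered}
\Delta_3\Phi\cdot\Delta_1\Phi=(1\otimes\Phi)\cdot\Delta_2\Phi\cdot(\Phi\otimes1),\\
\Delta_1R=\Phi^{312}R^{13}(\Phi^{132})^{-1}R^{23}\Phi,\qquad
\Delta_2R=(\Phi^{231})^{-1}R^{13}\Phi^{213}R^{12}\Phi^{-1},\\
\Phi^{321}=\Phi^{-1},\qquad \epsilon_1\Phi=\epsilon_2\Phi=\epsilon_3\Phi=1.
\end{gathered} \tag{4}$$

**Proposition 2.7.** *A crossing of two letters with sign $\pm$ has the value $\exp(\pm H/2)$, where $H$ is the chord joining the two upward strands.*

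A *local factor* is an element of $\mathcal A(\mathbb R)\otimes\mathbb C$ with constant term $1$, inserted at every extremum of one kind. There are four kinds: caps and cups, each run rightwards or leftwards.

**Theorem 2.8** (Le and Murakami [LM, Theorems 2, 3, 7, 8]). *Suppose that $\Phi$ satisfies (4) with $R=\exp(H/2)$. For a presentation $D$ of a link, form the product in which reassociations contribute the duplications of $\Phi^{\pm1}$, crossings contribute $R^{\pm1}$, and extrema contribute $1$. This product equals $Z^{\rm Kon}(D)$ up to local factors independent of $D$. Moreover, adding one to the framing of a component $K$ multiplies $Z^{\rm Kon}$ by $\exp(\theta_K/2)$.*

*Conclusion: proof of Theorem 1.1.* Let $D$ present a link $L$. The element $\Phi$ has no term of degree one, since a chord cannot meet three lines. Neither do $Z(\cap)$ and $Z(\cup)$, since these arcs are planar. By Propositions 2.4 and 2.7 in degree one, the Gauss integral of each component $K$ of the model therefore tends to its writhe $w(K)$. Passing to the limit in (2) gives
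$$Z^l(D)=Z^0(L)\prod_K\exp(w(K)\,\alpha_K). \tag{5}$$
So $Z^l$ is an invariant of framed links.

By the propositions and Theorem 2.8, $Z^l$ and $Z^{\rm Kon}$ agree up to local factors. Let $\nu(K)\in\mathbb Z^4$ count the rightward caps, leftward caps, rightward cups and leftward cups of $K$. The logarithms of the local factors define a linear map $\kappa:\mathbb Q^4\to\mathcal A(\mathbb R)\otimes\mathbb C$ such that
$$Z^l(D)=Z^{\rm Kon}(D)\prod_K\exp\big(\kappa(\nu(K))\big)_K .$$

For a knot, it follows that $\kappa(\nu(K))$ depends only on the framed isotopy class. Without changing this class, we can add $(1,0,1,0)$ or $(0,1,0,1)$ to $\nu$ by inserting a zigzag. We can also add $(2,0,0,2)$ by inserting two clockwise curls with opposite crossings. So $\kappa$ kills these three vectors. They span the hyperplane $\nu_1+\nu_2=\nu_3+\nu_4$, which contains $\nu(K)$ for every closed component. Hence $Z^l=Z^{\rm Kon}$ on all framed links.

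Formula (5) with zero writhes now gives $Z^0(L)=Z^{\rm Kon}(L_0)$. Applied to the unknot with framings $0$ and $1$, it gives
$$\alpha=\theta/2 .$$
Substituting these two equalities in (2) proves the theorem. ∎

## 3. Proofs of the propositions

### 3.1. Counting configurations

For $p\in(S^2)^E$, a *$p$-configuration* is a configuration $x$ with $\Psi(x)=p$. Its *sign* is the sign of the Jacobian of $\Psi$ at $x$, possibly zero. The change of variables formula gives
$$\int[G,x]\,\Psi^*\Omega=\int_{(S^2)^E}N(p)\,\Omega,\qquad N(p)=\sum_{\Psi(x)=p}\operatorname{sign}(x)\,[G,x].$$

Configurations of nonzero sign are isolated in $\Psi^{-1}(p)$. All the spaces and maps below form definable families, so the number of such configurations is bounded independently of $p$ and of the parameters. Thus all our integrals converge absolutely. By dominated convergence, **we may compute their limits by studying $N(p)$ for almost every fixed $p$**. The word *eventually* will mean "for all sufficiently small values of the parameters, depending on $p$".

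An edge *leaves* a set $A\subset V$ if exactly one of its ends is in $A$. Let $E_A$ be the set of edges with both ends in $A$.

Suppose that $A\subset T$ has at least two elements and at most three leaving edges. Then $2|E_A|\ge3|A|-3$. But the directions of the edges in $E_A$ depend only on the position of $A$ up to translation and dilation, that is, on $3|A|-4$ parameters. So $\Psi^*\Omega=0$.

We therefore consider only graphs with no such set $A$. These are the *principal* graphs of [P2].

### 3.2. An argument with dimensions

Let $G$ be connected. A *branch* is a set $A$ of at least two vertices with exactly one leaving edge. A branch contains a leg, the end in $A$ of its leaving edge is trivalent, and
$$2|E_A|=3|A\cap T|+|A\cap U|-1. \tag{6}$$

Let $W_p$ be the vector space of all maps $y:V\to\mathbb R^3$ with $y_e\in\mathbb Rp_e$ for every edge. Edges may collapse here. Let $\pi(y)\in\mathbb C^U$ be the horizontal position of the legs. The next lemma adapts the dimension count of [P1, §3.1].

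**Lemma 3.1.**

(a) *Fix $\zeta\in\mathbb C^U$. For almost every $p$, no nonconstant $y\in W_p$ has $\pi(y)=\zeta$.*

(b) *Fix a real affine line $\ell\subset\mathbb C^U$. For almost every $p$, if $y\in W_p$ is nonconstant and $\pi(y)\in\ell$, then every nonempty fibre of $y$ is a single vertex or a branch.*

(c) *For almost every $p$, there is a constant $C$ such that $\operatorname{diam}y\le C\operatorname{diam}\pi(y)$ for all $y\in W_p$.*

*Proof.* Fix the partition of $V$ into the fibres of $y$; there are finitely many choices. Let $E'$ be the set of edges joining distinct fibres.

A fibre without legs has three coordinates. It has at least three leaving edges, and at least four unless it is a single vertex. A fibre containing a leg has one coordinate once $\pi(y)$ is given, and it has at least one leaving edge.

So, given $\pi(y)$, the map $y$ depends up to vertical translation on at most $2|E'|-1$ parameters. It depends on at most $2|E'|-2$ if some fibre is neither a single vertex nor a branch. Letting $\pi(y)$ vary in $\ell$ adds one parameter.

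In each case to be excluded, the directions $\pm p_e$ for $e\in E'$ are thus smooth functions of fewer than $2|E'|$ parameters. They lie in a null set. This proves (a) and (b).

By (a) with $\zeta=0$, both diameters in (c) are norms on the finite-dimensional space $W_p/\{\text{constants}\}$. ∎

### 3.3. The separation of configurations

**Lemma 3.2.** *Let $G$ be connected. For almost every $p$, eventually every $p$-configuration on $L_{\varepsilon,\lambda}$ satisfies one of the following conditions.*

1. *Its legs all lie on one copy of $\cap$ or $\cup$, within the slice of that copy.*
2. *Its legs all lie on the blocks of one active slice, in the straight part, and they meet every block.*

*Proof.* Take $p$ satisfying Lemma 3.1(c). By Lemma 3.1(a), we may also assume that $\pi(W_p)$ contains no nonconstant vector of $\{0,1\}^U$ or $\{0,i\}^U$. Since $\pi(W_p)$ is a real vector space containing the constants,

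$(*)$ no vector of $\pi(W_p)$ takes exactly two values whose difference is real or purely imaginary.

Suppose that there are $p$-configurations $x$ satisfying neither condition, along a sequence $(\varepsilon,\lambda)\to(0,0)$. Put $d=\operatorname{diam}\pi(x)$. Then
$$0<\operatorname{diam}x\le Cd=O(\lambda).$$
After translating and passing to a subsequence, $\pi(x)/d$ converges to a vector $\zeta\in\pi(W_p)$ of diameter one.

Up to an error $o(d)$, the vector $\pi(x)$ consists of the positions of a set $S$ of letters at a single time. Indeed, the heights of the legs differ by at most $Cd$, and the slopes are $O(\lambda)$. The only exception is a leg on the curved part of a cap or cup, of width $\delta$ say. In that case, since condition 1 fails, another leg is on a different strand. Then $\delta=O(\varepsilon d)$, and we may replace the first leg by either letter of the cap or cup.

We may assume that $S$ and the slice containing this time are fixed. The set $S$ has at least two elements, since $\zeta$ is nonconstant.

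In a standard position, the smallest subword $(w'w'')$ containing $S$ splits it into a left part and a right part. Their diameters are $O(\varepsilon)$ times their distance. Suppose first that $S$ is not a set contained in the blocks of an active slice and meeting all of them. Then this splitting persists throughout the slice:

- Outside crossings, $S$ has the same splitting at both ends of the slice. The estimate is preserved by convex combinations of ordered real positions.
- In a crossing, a set contained in one block or disjoint from both moves by translation. In the remaining case, the smallest subword containing $S$ strictly contains $(w_1w_2)$. The displacements are then $O(\varepsilon)$ times the diameter of $S$.

So $\zeta$ takes two values with real difference, contrary to $(*)$.

Thus the slice is active, and $S$ lies in its blocks and meets all of them. Since condition 2 fails, the time tends to an end of the slice. By (3), the values of $\zeta$ are those of $b(0)$ or $b(1)$, up to translation and dilation. This again contradicts $(*)$. ∎

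### 3.4. The limit and its multiplicativity

*Proof of Proposition 2.4.* Fix a graph $G$. A *type* assigns each component of $G$ to a cap, a cup or an active slice. In the last case, it also assigns each leg of the component to a strand of a block, so that every block is met. By Lemma 3.2, $N(p)$ is eventually the sum of the contributions $N_j(p)$ of the finitely many types $j$.

After rescaling, the arc of a cap exhausts $\cap$. There are finitely many $p$-configurations of nonzero sign on $\cap$. So the components assigned to a cap eventually have exactly the same count as on $\cap$. The same holds for cups.

**The linear system.** Consider one component assigned to an active slice. Write
$$x=(\lambda c,t)+\delta y,$$
where $t$ is the height of $u_0$ in the slice. By (3), a leg $u$ on the block $w_k$ is at
$$y_u=\big(b_k(t+\delta h_u)+\varepsilon g(t+\delta h_u),\ h_u\big),\qquad h_{u_0}=0.$$
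The conditions $y_e\in\mathbb Rp_e$ form a square system of affine equations, with two equations for each edge. The unknowns are $t$, the heights $h_u$ for $u\neq u_0$, and the positions of the trivalent vertices. When its solution is a $p$-configuration, the sign of that configuration is the sign of the determinant.

The system converges to a *limit system*, in which $y_u=(b_k(t),h_u)$. For almost every $p$, the following four statements hold.

(i) *The limit system is invertible.* An element of its kernel gives $y\in W_p$ with $\pi(y)=t\zeta$, where $\zeta_u$ is the velocity $b_k'$ of the block of $u$. By Lemma 3.1(a), applied to $\zeta$ and to $0$, the map $y$ is constant. But $\zeta$ is nonconstant, since every block is met. So $t=0$ and $y=0$.

Consequently the actual system eventually has a unique solution, which tends to the solution $(t^0,y^0)$ of the limit system. The two determinants eventually have the same sign.

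(ii) *We have $t^0\ne0,1$, and distinct components have distinct times $t^0$.* By Lemma 3.1(a), any given value of $t^0$ occurs only for a null set of $p$. The second assertion then follows from Fubini's theorem.

If some $t^0$ is outside $[0,1]$, the type eventually contributes nothing.

(iii) *If $0<t^0<1$, every nonempty fibre of $y^0$ is a single vertex or a branch whose legs are all on one block.* This follows from Lemma 3.1(b).

Call a branch *thin* if its legs are all on one block. This property depends only on the type.

(iv) *The map $y^0$ is constant on every thin branch $A$.* Take as unknowns in $A$ the positions relative to one of its legs. In the limit system, the equations of $E_A$ are homogeneous and involve only these unknowns. By (6), they form a square subsystem. The whole matrix is thus block triangular, so this subsystem is invertible by (i). Its only solution is zero.

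**Types without thin branches.** By (iii), $y^0$ is injective on each component in an active slice. Eventually, therefore, the actual solution is a $p$-configuration exactly when $(t^0,y^0)$ is one in $C_G(b)$. The signs agree. The actual diagram is the lift of the limit diagram prescribed by the type, with the components stacked in the order of their times.

By (iv), a graph with a thin branch has no $p$-configuration in $C_G(b)$. So summing over all lifts gives exactly the count for the duplication of $Z(b)$.

**Types with a thin branch.** These cancel by the reflection of Kontsevich and Bott–Taubes [Ko, BT], which Poirier also uses at this step.

Choose a maximal thin branch $A$, independently of $p$. Let $v\in A$ be the end of its leaving edge, and let $v_1,v_2\in A$ be the other neighbours of $v$. We may orient the corresponding edges as $v_1\to v\to v_2$. Let $p'$ be obtained from $p$ by exchanging their directions. We claim that eventually
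$$N_j(p')=-N_j(p). \tag{7}$$

The reflection
$$y_v\longmapsto y_{v_1}+y_{v_2}-y_v$$
exchanges these two edge vectors and fixes the other vectors of $E_A$. It has determinant $-1$, whereas exchanging two pairs of equations has determinant $+1$. So the subsystem in (iv) has opposite determinants at $p$ and $p'$. The other diagonal block is unchanged. Hence the full limit determinants are opposite.

By (iv), the limit solution is the same for $p$ and $p'$. If $0<t^0<1$, then $A$ is a fibre of $y^0$, by (iii) and maximality. An edge joining different fibres eventually points the same way in the two actual solutions. Likewise, legs on one strand which belong to different fibres eventually come in the same order.

It remains to compare the actual solutions inside a fibre $B$ which is a thin branch. The equations of $E_B$ eventually determine $x|_B$ from the height of one leg, because their matrix tends to the invertible matrix in (iv). The strands of the block lie on parallel lines, or on lines meeting outside the slice. Changing that height within the slice therefore changes $x|_B$ only by a translation or a positive homothety preserving these lines.

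Up to such a map, $x|_B$ is the same for $p$ and $p'$ when $B\ne A$, and the two restrictions to $A$ differ by the reflection of $v$. So one actual solution is a $p$-configuration exactly when the other is a $p'$-configuration. Their diagrams are then equal and their signs are opposite. This proves (7). Since $p\mapsto p'$ preserves the measure, $\int N_j\,\Omega$ tends to zero.

**The product.** The limit of the integral of $G$ is now a sum over all ways of distributing its components among the slices. Each term is a product of the integrals stated in the proposition. Given graphs $G_1,\dots,G_q$ with disjoint union isomorphic to $G$, the number of distributions producing them is $|\operatorname{Aut}G|/\prod_k|\operatorname{Aut}G_k|$. So the sum (1) factors as claimed. ∎

### 3.5. The isotopy invariance for braids

*Proof of Proposition 2.5.* Add motionless slices so that the two models have the same height, and fix $\varepsilon$. Before multiplication by $\lambda$, the models are two paths $z_0(h)$ and $z_1(h)$ of planar configurations. They are homotopic relative to the bottom and top slices.

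By the Weierstrass approximation theorem, we may take a homotopy of the form
$$z_s(h)=(1-s)z_0(h)+sz_1(h)+s(1-s)\,\psi(h)\,f(s,h).$$
Here $f$ is polynomial, and $\psi$ is a smooth definable function which is positive between the two outer slices and zero on them. The braids $\lambda z_s$ form a definable family with slopes $O(\lambda)$.

Apply Stokes' theorem to the Bott–Taubes compactifications of their configuration spaces, fibred over $s\in[0,1]$. We recall the standard cancellations, none of which uses that the strands are closed.

- If a set $A\subset T$ goes to infinity, then at least $3|A|/2$ edge directions depend on $3|A|-1$ parameters. The form vanishes.
- Collisions of the two ends of an edge which is not a chord, or of two consecutive legs not joined by an edge, cancel by IHX and STU.
- If any other disconnected set collides, one of its parts can be translated without changing $\Psi$. The form vanishes.
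- Suppose that a connected set $A$ of at least three vertices collides, and that $A$ is not a component. It then has a trivalent vertex with one or two edges in $E_A$. In the first case, this vertex can slide along its edge, and the form vanishes. In the second, the reflection used in §3.4 shows that the integral is zero.

Two kinds of faces remain. We show that, for almost every $p$, neither contains a point of $\Psi^{-1}(p)$ when $\lambda$ is small.

On an *anomalous face*, a whole component collapses. Its infinitesimal configuration is a nonconstant $y\in W_p$ with its legs on a tangent line to the braid. Thus $\operatorname{diam}\pi(y)\le O(\lambda)\operatorname{diam}y$, which eventually contradicts Lemma 3.1(c).

On an *end face*, a leg is at an endpoint of a strand. By Lemma 3.1(c), its component has diameter $O(\lambda)$, so it eventually lies in the bottom or top slice. Dividing by $\lambda$ gives a nonconstant $y\in W_p$ whose legs have horizontal coordinates in a fixed finite set. Lemma 3.1(a) excludes this.

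By §3.1, the integrals over these faces tend to zero with $\lambda$. So, for every fixed $\varepsilon$, the difference between the integrals of the two models tends to zero. Their joint limits, which exist by Proposition 2.4, are therefore equal. ∎

### 3.6. The axioms of the associator

*Proof of Proposition 2.6.* A reassociation followed by its converse presents the trivial braid. The two sides of each of the first three equations in (4) come from presentations of isotopic braids. These four assertions thus follow from Propositions 2.4 and 2.5.

The rotation $(z,h)\mapsto(1-z,h)$ preserves $\Omega$ and all orientations. It sends the path $(0,t,1)$ to $(1,1-t,0)$, which is the converse path with strands $1$ and $3$ exchanged. So $\Phi^{321}=\Phi^{-1}$.

Every nonempty diagram in $\Phi$ has a leg on each strand, so $\epsilon_k\Phi=1$. ∎

### 3.7. Computation of the twist

For a connected graph $G$, consider the configurations on the two lines $\{0\}\times\mathbb R$ and $\{\zeta\}\times\mathbb R$ which meet both lines, where $\zeta\in\mathbb C^*$ varies. Let $Q_G$ be their quotient by vertical translations and positive dilations. Orient it by normalising $|\zeta|=1$ and letting $\arg\zeta$ take the place of the height of $u_0$.

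**Lemma 3.3.** *If $G$ has degree $n\ge2$, then $\displaystyle\int_{Q_G}[G,y]\,\Psi^*\Omega=0$.*

*Proof.* Put $m=n-1\geq1$. Discard the null set where two vertices have the same height. Fix the line of each leg and the order of all the heights, and normalise the lowest and highest heights to $0$ and $1$.

The resulting piece of $Q_G$ is $B\times\mathbb C^*\times\mathbb C^T$, where $B$ is an open simplex of dimension $2m$. It is connected, and its diagram is constant. It suffices to show that $\Psi^*\Omega$ has integral zero on $B\times\mathbb C\times\mathbb C^T$.

**Reduction to a Gaussian.** Write $y_e=(z_e,h_e)$. The sign of $h_e$ is constant on $B$. In the coordinate $w=z/h$ on a hemisphere, the area form is a constant multiple of $(1+|w|^2)^{-3/2}\,dw\wedge d\bar w$, and
$$(1+|w|^2)^{-3/2}=\frac1{\Gamma(3/2)}\int_0^\infty a^{1/2}e^{-a}\,e^{-a|w|^2}\,da.$$
Use this formula for every edge. Its integrand is positive, and our integral converges absolutely by §3.1, so Fubini's theorem applies. It is therefore enough to prove that, for all fixed $a_e>0$, the form
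$$\eta=e^{-\|w\|^2}\bigwedge_{e\in E}dw_e\wedge d\bar w_e,\qquad w_e=\sqrt{a_e}\,\frac{z_e}{h_e},$$
has integral zero along each fibre $\mathbb C\times\mathbb C^T$.

**The fibre integral.** Fix a point of $B$. On its fibre, $w$ is a complex linear map to $\mathbb C^E$. This map is injective, because $G$ is connected and has a leg on each line. Its image $F$ has complex codimension $|E|-|T|-1=m$. We have
$$dw=Sw+d'w,\qquad S=\operatorname{diag}(-dh_e/h_e),$$
where the differential $d'w$ along the fibre takes values in $F$.

The entries of the diagonal matrix $S$ are real one-forms. So $S$ is Hermitian and $S\wedge S=0$. In a unitary basis adapted to $F\oplus F^\perp$ at our fixed point, write
$$S=\begin{pmatrix}*&P^*\\ P&\Theta\end{pmatrix}.$$
The lower right block of $S\wedge S=0$ reads
$$P\wedge P^*=-\Theta\wedge\Theta. \tag{8}$$

The expression for $\eta$ is the same in every unitary basis. The $F^\perp$-components of $dw$ are the $m$ one-forms $(Pw)_k$ on $B$. Their product with their conjugates already has the top degree $2m$ on $B$. The $F$-components therefore contribute only the volume form of $F$. Up to constant factors, the fibre integral is
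$$\int_F e^{-\|w\|^2}\bigwedge_{k=1}^m(Pw)_k\wedge\overline{(Pw)_k}\ \,d\mathrm{vol}(w)\ =\ \det(P\wedge P^*).$$
This equality is Wick's formula. The pairings of the $m$ factors $w$ with the $m$ factors $\bar w$ are indexed by permutations, and reordering the one-forms produces the sign of the permutation. The determinant makes sense because two-forms commute.

By (8), it remains to show that $\det(\Theta^2)=0$. We use Rosset's trace argument [Ro]. Moving a one-form past $2k-1$ others gives
$$\operatorname{tr}\Theta^{2k}=-\operatorname{tr}\Theta^{2k}\qquad(k\ge1).$$
So all positive powers of $\Theta^2$ have trace zero. Since $m\ge1$, Newton's identities give $\det(\Theta^2)=0$. ∎

*Proof of Proposition 2.7.* Let $b$ be the path of one slice of a crossing with sign $\pm$. The argument of $\zeta=b_2-b_1$ varies monotonically by $\pm\pi/2$. For connected $G$, translation and dilation identify $C_G(b)$ with the part of $Q_G$ over this quarter circle, with orientation sign $\pm$.

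Rotations about the vertical axis preserve the integrand. So the connected graphs contribute $X\,d(\arg\zeta)/2\pi$ at each time, where
$$X=\sum_{G\text{ connected}}\frac1{|\operatorname{Aut}G|}\int_{Q_G}[G,y]\,\Psi^*\Omega .$$
Integrating over the ordered times of the components gives $Z(b)=\exp(\pm X/4)$.

By Lemma 3.3, only the chord contributes to $X$. It has two automorphisms and two placements on the lines. For each placement, $\Psi$ is an orientation-preserving diffeomorphism onto the sphere minus its poles. Hence $X=H$, and the two slices together give $\exp(\pm H/2)$. ∎
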